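\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newenvironment{pf}{\noindent{\bf Proof. }}{\hfill$\Box$\medskip}
\newcommand{\head}[1]{\vskip.15in\noindent{\bf #1}\vskip.1in}
\newcommand{\Z}{{\bf Z}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\hc}{\operatorname{hc}}
\newcommand{\ot}{\otimes}
\newcommand{\CC}{{\cal C}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE Supertraces, Tilting Modules and\\[4pt]
Hamiltonian Cycles Modulo Prime Powers}
\vskip.3in
{\bf Abstract}
\end{center}
\begin{quote}
Let $m\geq5$ be odd and let $\ell$ be the largest prime power dividing $m$.
We show that the Hamiltonian cycles of an $n$-vertex graph, given with a path
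decomposition of width $w$, can be counted modulo $m$ in time
$(4+2\cos(\pi/\ell)+\varepsilon)^w n^{O(1)}$. Under the randomized Strong
Exponential Time Hypothesis this base is optimal. In particular every further
power of an odd prime makes the problem strictly harder. We also determine, up
to a factor $O(k)$, how many invariant factors of the matchings connectivity
matrix on $k$ points are not divisible by $\ell$.
\end{quote}

\head{I. Introduction}

The cost of counting Hamiltonian cycles in a graph of pathwidth $w$ depends on
the ring in which one counts. Bodlaender, Cygan, Kratsch and Nederlof
\cite{BCKN} compute the exact number in time $6^w n^{O(1)}$. For its parity,
Cygan, Kratsch and Nederlof \cite{CKN} reduce the base to $2+\sqrt2$. The
difference is explained by the {\em matchings connectivity matrix} $M_k$. Its
rows and columns are the perfect matchings of $k$ points, and $M_k(A,B)$ is $1$
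if $A\cup B$ is a single cycle and $0$ otherwise. Its rank modulo $2$ is
$2^{k/2-1}$ \cite{CKN}.

Curticapean, Lindzey and Nederlof \cite{CLN} proved that the rational rank of
$M_k$ is $4^k$ up to polynomial factors. They deduced that the base $6$ is
optimal for exact counting under the Strong Exponential Time Hypothesis (SETH).
Modulo an odd prime they obtained the lower bound $3.97$, leaving the optimal
base undetermined between $3.97$ and $6$. These are the closest earlier results
known to us.

Prime powers raise a further difficulty. The reduction of \cite{CLN} takes an
invertible submatrix of fixed size and uses many copies of it. Modulo $p^e$ such
a submatrix sees only the rank modulo $p$. A submatrix divisible by $p$ cannot
be used in the same way, because $e$ copies of it already give zero.

In this paper we determine the optimal base for every odd modulus $m\geq5$. It is
$4+2\cos(\pi/\ell)$, where $\ell$ is the largest prime power dividing $m$.
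The precise statements are theorems \ref{alg}, \ref{main} and \ref{rank}. We let
the cycles carry a graded space of superdimension zero, the vector module of
$osp(2|2)$. All cycles then have weight zero, except for one marked cycle on
which the supertrace is altered. This device is familiar from the link
polynomials of type-I superalgebras \cite{GLZ,GPT}. The algorithm discards
summands on which all supertraces are divisible by $\ell$. The lower bound rests
on an identity, lemma \ref{frame}, which lets eight additional strands simulate
any number of marked cycles. The factor $p^{e-1}$ is then paid only once in the
whole reduction.

Section II fixes notation for diagrams and circuits, and section III collects
what we need about tilting modules for $SL_2$. The algorithm is given in section
IV. Section V contains the identity just mentioned, and section VI converts
circuits into graphs. The lower bounds and some examples are in section VII.
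Section VIII records the cases that are not settled here.

\head{II. Preliminaries}

Let $p$ be a prime, $\ell=p^e$ with $e\geq1$, and let $R=\Z_p$ be the ring of
$p$-adic integers. All modules are free of finite rank and $\Z/2$-graded, and
tensor factors are permuted with the usual sign rule. Let $H=R^2$ be even, with
the hyperbolic symmetric form, and let $E=R^2$ be odd, with the standard skew
form. Put
\[
V=H\oplus E,\qquad W=R\,o\oplus V\oplus R\,d ,
\]
where $o$ and $d$ are even basis vectors. The group scheme $SL_2$ acts on $E$,
and for odd $p$ the group scheme $O_2$ acts on $H$. Both act trivially on the
other summands. We write $G=O_2\times SL_2$.

The two forms make up an even, supersymmetric, nondegenerate form
$\langle\ ,\ \rangle$ on $V$. Let
\[
h\in H\ot H,\qquad x\in E\ot E,\qquad g=h+x\in V\ot V
\]
be the tensors dual to the forms on $H$, $E$ and $V$. They are even and fixed by
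the graded flip. Hence a perfect matching of $k$ points, with each chord coloured
$h$, $x$ or $g$, defines a vector in $V^{\ot k}$ without any ambiguity of sign.
Contraction of two points joins the chords that end there. A curve containing
both an $h$-chord and an $x$-chord gives zero. Otherwise a curve takes the colour
$h$ or $x$ if that colour occurs on it, and the colour $g$ if neither does.
A closed curve contributes the corresponding superdimension:
\begin{equation}\label{loops}
2\ \text{ for } h,\qquad -2\ \text{ for } x,\qquad 0\ \text{ for } g .
\end{equation}

A {\em diagram} has $u$ input legs and $v$ output legs. Each leg is labelled $o$,
$d$ or $\bullet$, and the legs labelled $\bullet$ carry a coloured perfect
matching. The labels select the summands $Ro$, $Rd$, $V$ of $W$, so a diagram
defines a linear map $W^{\ot u}\to W^{\ot v}$. A {\em gate} is a formal
$R$-linear combination of one or more diagrams with the same legs; zero
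coefficients are allowed. It is {\em plain} if all its chords have colour $g$.

A {\em circuit} is a sequence of gates, each of which consumes some of the wires
present and creates new ones. Its {\em width} is the largest number of wires
present at one time. It is {\em closed} if no wires are present at the beginning
or at the end. Plain gates can be composed formally: we glue diagrams and discard
each term that has mismatched labels or a closed curve. By (\ref{loops}) this
agrees with composition of linear maps.

\begin{Definition}
Let $\CC$ be a closed circuit of plain gates. Choose one diagram in every gate,
so that the two ends of each wire have the same label and the chords form exactly
one closed curve. The sum over all such choices of the product of the
coefficients is denoted by $\Ham(\CC)$.
\end{Definition}

\begin{Lemma}\label{fft}
For odd $p$, every $G$-equivariant map $W^{\ot u}\to W^{\ot v}$ is given by a
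gate. For a map between tensor powers of $V$, all legs may be labelled $\bullet$.
\end{Lemma}

\begin{pf}
By duality it suffices to know that the $O_2$-invariants of $H^{\ot i}$ and the
$SL_2$-invariants of $E^{\ot j}$ are spanned by matchings. In characteristic
$p\neq2$ this is the first fundamental theorem of De Concini and Procesi
\cite{DP}. The invariants over $R$ form a saturated submodule, so the statement
over $R$ follows from Nakayama's lemma.
\end{pf}

We write $\hc(\Gamma)$ for the number of Hamiltonian cycles of a graph $\Gamma$.
Input graphs are simple and undirected, and come with a path decomposition.
By {\em randomized SETH} we mean that for every $\eta>0$ there is an $r$ such
that $r$-SAT on $n$ variables has no bounded-error algorithm with running time
$2^{(1-\eta)n}n^{O(1)}$. By \cite{CIKP} it implies the same statement for
formulas promised to have at most one satisfying assignment.

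\head{III. Tilting Modules and Divisibility of Supertraces}

A {\em tilting module} is an $SL_2$-summand of a direct sum of tensor powers of
$E$. Thus $V$ and $W$ are tilting. We use three standard facts. For the first two
see \cite{Don,TW}, for the third \cite{BEO}, and for lifting from characteristic
$p$ to $R$ see \cite[Part II, Chapter E]{Jan}.

\begin{itemize}
\item[(T1)] Every tilting module is a direct sum of indecomposable modules
$T(a)$, $a\geq0$, with multiplicities determined by its character. The module
$T(a)$ has highest weight $a$ and is a summand of $E^{\ot a}$.
\item[(T2)] If $a+1=a_0+a_1p+\cdots+a_rp^r$ in base $p$, with $a_r\neq0$, then
the ordinary character of $T(a)$ is
\[
\frac{z^{a_rp^r}-z^{-a_rp^r}}{z-z^{-1}}
\prod_{i<r,\ a_i\neq0}\bigl(z^{a_ip^i}+z^{-a_ip^i}\bigr).
\]
\item[(T3)] Let $I_j$ consist of the direct sums of modules $T(a)$ with
$a\geq p^j-1$. It is stable under tensoring with any tilting module.
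If $T\in I_j\setminus I_{j+1}$, then every member of $I_j$ is a summand of
$T\ot Y$ for some tilting module $Y$.
\end{itemize}
For an indecomposable member of $I_j$ we may take $Y$ to be a tensor power of
$E$, by (T1).

Let $D(T)$ be the value of the character of $T$ at $z=\exp(\pi\sqrt{-1}/\ell)$.
It is additive and multiplicative, and
\[
\gamma_\ell:=D(V)=2+2\cos(\pi/\ell),\qquad
\beta_\ell:=D(W)=4+2\cos(\pi/\ell).
\]
From (T2) we obtain
\begin{equation}\label{pos}
D(T(a))>0\ \text{ for } a\leq\ell-2,\qquad D(T(a))=0\ \text{ for } a\geq\ell-1 .
\end{equation}
Indeed, if $r\geq e$ then the first factor vanishes. If $r<e$, then
$0<a_rp^r<\ell$ and $a_ip^i<\ell/2$ for $i<r$, so every factor is positive.

The next lemma is the usual partial trace argument; compare \cite{HW}.

\begin{Lemma}\label{negl}
If $N\in I_e$ and $f:R\to N$, $f':N\to R$ are $SL_2$-equivariant, then
$f'f\in\ell R$.
\end{Lemma}

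\begin{pf}
By (T3) we may assume that $N=T(\ell-1)\ot Y$. We have $f'f=\str(ff')$.
By (T2) the module $T(\ell-1)$ has rank $\ell$ and is absolutely irreducible over
${\bf Q}_p$. The partial supertrace of $ff'$ over $Y$ is an endomorphism of this
module, hence a scalar $c\in R$. Therefore $f'f=\pm c\ell$.
\end{pf}

\begin{Lemma}\label{growth}
Let $U$ be $V$ or $W$. There are constants $c,C>0$, depending only on $\ell$,
such that the following hold for every $b\geq1$.
\begin{itemize}
\item[(i)] As an $SL_2$-module, $U^{\ot b}=Q\oplus N$ with $N\in I_e$ and
${\rm rank}\,Q\leq C\,D(U)^b$.
\item[(ii)] If $p$ is odd, there are $T=T(a)$ with $a\leq\ell-2$, a set $\Lambda$
with $|\Lambda|\geq c\,D(U)^b/(b+1)$, and $G$-equivariant maps
$\iota_\lambda:T\to U^{\ot b}$ and $\pi_\lambda:U^{\ot b}\to T$ for
$\lambda\in\Lambda$, such that
$\pi_\lambda\iota_{\lambda'}=\delta_{\lambda\lambda'}\,{\rm id}_T$.
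\end{itemize}
\end{Lemma}

\begin{pf}
(i) Let $n_a$ be the multiplicity of $T(a)$ in $U^{\ot b}$, and let $Q$ collect
the summands with $a\leq\ell-2$. By (\ref{pos}),
$\sum_{a\leq\ell-2}n_aD(T(a))=D(U)^b$. Take for $C$ the largest of the ratios
${\rm rank}\,T(a)/D(T(a))$ with $a\leq\ell-2$.

(ii) Write $U=H\oplus U'$ and $\theta=D(U')$, so that $1\leq\theta\leq4$.
Since $p$ is odd, the $O_2$-invariants of $U^{\ot b}$ form a $G$-summand $U_0$.
For even $j$ the invariants of $H^{\ot j}$ have rank at least
$\frac12\binom{j}{j/2}\geq 2^{j}/(2(j+1))$. Hence
\[
D(U_0)\geq\frac1{2(b+1)}\sum_{j\ {\rm even}}\binom bj2^j\theta^{b-j}
=\frac{(\theta+2)^b+(\theta-2)^b}{4(b+1)}\geq\frac{D(U)^b}{6(b+1)},
\]
because $|\theta-2|\leq(\theta+2)/3$. By (\ref{pos}), one of the finitely many
$T(a)$ with $a\leq\ell-2$ occurs in $U_0$ with the required multiplicity. Take
the inclusions and projections of its copies.
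\end{pf}

\head{IV. The Counting Algorithm}

\begin{Theorem}\label{alg}
Fix a prime power $\ell$ and $\varepsilon>0$. Given a graph $\Gamma$ with $n$
vertices and a path decomposition of width $w$, the residue of $2\hc(\Gamma)$
modulo $\ell$ can be computed deterministically in time
$(\beta_\ell+\varepsilon)^wn^{O(1)}$.
\end{Theorem}

\begin{pf}
We first express $-2\hc(\Gamma)$ by a circuit on $w+1$ wires. Define
$\sigma:W\ot V\to W$ by
\[
\sigma(o\ot v)=v,\qquad \sigma(u\ot v)=\langle u,v\rangle\,d,\qquad
\sigma(d\ot v)=0\qquad(u,v\in V).
\]
Mark one vertex of $\Gamma$. At that vertex we modify $\sigma$ by pairing only
the $E$-components of $u$ and $v$.

Start with every wire in the state $o$ and scan the decomposition. A vertex is
assigned a free wire when it enters. Each edge is treated once, at a time when
both its ends are present. We then apply $1+\tau$, where $\tau$ creates the
tensor $g$ and feeds its two factors into the two wires by $\sigma$. When a
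vertex leaves, we apply to its wire the map that sends $d$ to $o$ and kills $o$
and $V$. At the end we read off the coefficient of $o\ot\cdots\ot o$.

Expanding the factors $1+\tau$ gives a sum over sets of edges. Only the spanning
$2$-regular subgraphs survive. By (\ref{loops}), the cycle through the marked
vertex contributes $-2$ and every other cycle contributes $0$. The value is
therefore $-2\hc(\Gamma)$.

Now choose $b$ with $C\beta_\ell^b\leq(\beta_\ell+\varepsilon)^b$. Group the
wires into blocks of size $b$, adding idle wires if necessary. Let $\Pi$ be the
projection of $W^{\ot b}$ onto $Q$ along $N$, as in lemma \ref{growth}(i).
Inserting $\Pi$ on one block at one moment changes the value by a composite of
equivariant maps $R\to N\ot Y\to R$, where $Y$ is the product of the other
blocks. By lemma \ref{negl} the change is divisible by $\ell$. Since $\Pi$ is
equivariant, we may repeat this until $\Pi$ stands on every block before and
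after every operation.

The computation then takes place in $(Q/\ell Q)^{\ot\lceil(w+1)/b\rceil}$, which
has rank $O((\beta_\ell+\varepsilon)^w)$. Each operation acts on at most two
blocks, by a matrix from a fixed finite list. In a homogeneous basis of $Q$ the
signs from the grading are read off from the parities of the basis vectors.
Thus each of the polynomially many operations takes time
$(\beta_\ell+\varepsilon)^wn^{O(1)}$.
\end{pf}

\head{V. Removal of the Colours}

From now on $p$ is odd. A graph can impose only the condition that there is one
closed curve, whereas the gates of lemma \ref{fft} involve coloured curves.
We show that the colours can be simulated at the cost of eight wires.

Subscripts will indicate the points joined by a chord. Put
\[
\mu=x_{11'}x_{22'}-x_{12'}x_{21'}\in E^{\ot4},\qquad
\Delta=\det(x_{ij'})_{1\leq i,j\leq3}\in E^{\ot6}.
\]
As an operator on $E\ot E$, the tensor $\mu$ is the identity minus the graded
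flip. This operator $\hat\mu$ is twice the projection onto the ordinary symmetric
square $L=T(2)$.

Write $y\prec y'$ if $y$ is the image of $y'$ under a plain gate all of whose
legs are labelled $\bullet$. This relation is transitive and is preserved by
tensoring both sides with a vector. For fixed $y'$, the vectors $y\prec y'$ in a
given tensor power form an $R$-submodule stable under permutations.

\begin{Lemma}\label{frame}
The vector $F=\mu\ot x\ot x\in V^{\ot8}$ satisfies
\[
F\prec x^{\ot3}\qquad\text{and}\qquad F\ot x\prec F .
\]
\end{Lemma}

\begin{pf}
Since $H$ has rank two, $\det(h_{ij'})_{1\leq i,j\leq3}=0$. Substituting $h=g-x$
expresses $\Delta$ as a combination of matchings with at most two $x$-chords, the
other chords being $g$. A spare copy of $x$ can be removed by contracting it,
which gives the unit $-2$. Hence
\begin{equation}\label{det}
\Delta\prec x\ot x .
\end{equation}

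The tensor $x_{12}x_{34}+x_{13}x_{24}+x_{14}x_{23}$ is fixed by all graded
permutations. It is thus alternating in the ordinary sense, and it vanishes
because $E$ has rank two. Let $c_{ij}$ denote contraction of the points $i,j$ and
$s_{ij}$ their graded transposition. Read as an identity of operators on
$E\ot E$, this vanishing says that
\begin{equation}\label{binor}
x_{ij}\,c_{ij}(y)=-(1+s_{ij})\,y\qquad\text{for } y\in E^{\ot k}.
\end{equation}
Consequently, if $y'$ is obtained from $y\in E^{\ot k}$ by $r$ contractions, then
$y'\ot x^{\ot r}\prec y$.

Now $c_{33'}(\Delta)=-4\mu$. The two terms containing $x_{33'}$ contribute
$-2\mu$, and so do the other four together. Therefore
$\mu\ot x\prec\Delta\prec x\ot x$. Tensoring with $x$ gives the first assertion.

Since $\hat\mu^2=2\hat\mu$, two contractions turn $\mu\ot\mu$ into $2\mu$.
So three contractions turn $\mu\ot\Delta$ into $-8\mu$. By (\ref{binor}) and
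(\ref{det}),
\[
\mu\ot x^{\ot3}\prec\mu\ot\Delta\prec\mu\ot x\ot x ,
\]
which is the second assertion.
\end{pf}

\begin{Lemma}\label{six}
The matrix $M_6$ is invertible over $R$.
\end{Lemma}

\begin{pf}
Two matchings of six points form one cycle exactly when they have no common
chord. Each matching is disjoint from $8$ others. Any two distinct matchings,
whether or not they share a chord, are both disjoint from exactly $4$ others.
With $J$ the all-one matrix we get $M_6J=8J$ and $M_6^2=4I+4J$. Thus
$M_6^{-1}=\frac14M_6-\frac18J$.
\end{pf}

Call a gate {\em anchored} if one of its legs is labelled $\bullet$ in all of its
diagrams.

\begin{Proposition}\label{plain}
Let $\CC$ be a circuit without inputs whose output is a vector $y\in V^{\ot4}$.
There is a closed circuit $\CC'$ of anchored plain gates with
\[
\Ham(\CC')=\langle\mu,y\rangle .
\]
It consists of two fixed initial gates, one gate for each gate of $\CC$, and a
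fixed final gate. Each middle gate depends only on the corresponding gate of
$\CC$. The wires between them are those of $\CC$ together with eight wires that
are always labelled $\bullet$.
\end{Proposition}

\begin{pf}
Let $\Theta$ be a gate of $\CC$ with $r$ legs. Substitute $h=g-x$, so that only
the colours $g$ and $x$ occur. An $x$-chord can be produced by attaching
$g$-chords to a copy of $x$ supplied from outside. Unused copies are contracted
and the factors $-2$ divided out. So there is a plain gate sending
$x^{\ot r}\ot u$ to $\Theta(u)$. Compose it with $r$ applications of the gate
$F\mapsto F\ot x$ of lemma \ref{frame}. This gives an anchored plain gate
$\Theta'$ with
\[
\Theta'(F\ot u)=F\ot\Theta(u)\qquad\text{for all } u.
\]

Consider the plain circuit on six input wires which applies the gate
$x^{\ot3}\mapsto F$, then all the gates $\Theta'$, and then a final gate. The
final gate contracts the factor $\mu$ of $F$ with the four outputs of $\CC$,
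contracts the two factors $x$, and divides by $4$. This circuit sends $x^{\ot3}$
to $\langle\mu,y\rangle$. Its formal composite is a combination $\sum_A\nu_AA$ of
plain matchings of six points, so
\[
\sum_A\nu_A\,\langle x^{\ot3},A\rangle=\langle\mu,y\rangle .
\]
By lemma \ref{six} there are $\kappa_B\in R$, independent of $\CC$, such that
$\sum_B\kappa_BM_6(B,A)=\langle x^{\ot3},A\rangle$ for all $A$. Put the gate
$\sum_B\kappa_BB$ in front to obtain $\CC'$. A term discarded in the formal
composition contributes nothing to $\Ham(\CC')$: either its labels are
mismatched, or it has a closed curve that misses the first gate. Hence
$\Ham(\CC')=\sum_{A,B}\kappa_BM_6(B,A)\nu_A=\langle\mu,y\rangle$.
\end{pf}

\head{VI. From Circuits to Graphs}

Gadgets that realize prescribed combinations of partial solutions appear in
\cite{CKN,CLN}. We include a construction which works for any modulus.

\begin{Proposition}\label{graph}
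Fix a finite list of anchored plain gates. From a closed circuit $\CC$ of width
$w$ built from these gates, one can construct in polynomial time a simple graph
$\Gamma$, with a path decomposition of width $w+O(1)$, such that
$\hc(\Gamma)\equiv\Ham(\CC)\pmod\ell$.
\end{Proposition}

\begin{pf}
We first build a multigraph with constraints of the form ``exactly one of these
two edges is used''. Take a vertex for every wire.

For each gate, replace its coefficients by their representatives in
$\{1,\ldots,\ell\}$. List its diagrams with these multiplicities as
$A_1,\ldots,A_N$. Let $z_0$ be the vertex of an anchoring leg, and add new
vertices $z_1,\ldots,z_{N+1}$. Join $z_0$ to $z_1$ by $N$ parallel edges
$f_1,\ldots,f_N$. For $1\leq i\leq N$, join $z_i$ to $z_{i+1}$ by two parallel
edges $f_i',f_i''$. In the rest of the construction for this gate, $z_{N+1}$
takes the place of $z_0$.

For each $i$ introduce a set $K_i$ of new edges, one for each chord of $A_i$.
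There is at least one, since the gate is anchored. Replace one of them by a path
running, in a fixed order, through the vertices of all output legs labelled $d$
and all input legs labelled $o$. Constrain the pair $\{f_i,f_i'\}$ and every pair
$\{f_i',f\}$ with $f\in K_i$.

A Hamiltonian cycle cannot contain two parallel edges, and it must visit
$z_1,\ldots,z_N$. So it uses exactly one edge from each parallel class, and in
particular exactly one $f_i$. The constraints then determine its other edges in
the chain, and force it to use all of $K_i$ and no edge of any other $K_j$.
The vertex of a wire has degree two exactly when the labels at the two ends of
the wire agree. Thus the Hamiltonian cycles satisfying the constraints correspond
bijectively to the choices counted by $\Ham(\CC)$, taken with multiplicity.

We remove the constraints one at a time by the exclusive-or gadget of \cite{GJT}.
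Replace the constrained edges $uv$ and $u'v'$ by paths $ua_1a_2a_3a_4v$ and
$u'b_1b_2b_3b_4v'$, and join each $a_i$ to $b_i$ through a new vertex of degree
two. A Hamiltonian cycle contains all four of these rungs. Along each of the two
paths it therefore uses either the first, third and fifth edges, or the second
and fourth. Equal patterns on the two paths create a short cycle. Unequal
patterns give one path through all the new vertices, from $u$ to $v$ or from $u'$
to $v'$. Hence the number of cycles is preserved. Any further constraint on $uv$
is transferred to $ua_1$, and likewise for $u'v'$. At the end every original edge
other than the $f_i''$ has been subdivided, so the graph is simple.

Each gate has received $O(1)$ vertices of its own. Take one bag for each gate,
containing these vertices and the vertices of all wires present just before or
just after it. This is a path decomposition of width $w+O(1)$.
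\end{pf}

\head{VII. Optimal Bases and Ranks}

Throughout this section $\ell=p^e\geq5$ is odd. We shall store information in
many parallel copies of a module $T=T(a)$. Closing each copy separately would
multiply the answer by a high power of the rank of $T$, which may be divisible by
$p$. The next lemma closes them all together.

\begin{Lemma}\label{close}
Let $T=T(a)$ with $a\leq\ell-2$, and let $t\geq1$. There are an integer $j$, a
summand $Z$ of a tensor power of $E$, and $SL_2$-equivariant maps
\[
E^{\ot(2+j)}\ \stackrel{\alpha}{\longrightarrow}\ Z\ot T^{\ot t}\
\stackrel{\omega}{\longrightarrow}\ E^{\ot(2+j)}
\qquad\text{with}\qquad
\str\bigl((\hat\mu\ot1)\,\omega\alpha\bigr)=2p^{e-1}.
\]
The map $\alpha$ consists of an initial step and $t$ steps each creating one
factor $T$. The map $\omega$ consists of $t$ steps each absorbing one factor $T$,
and a final step. All these steps, as well as $j$ and $Z$, come from a finite
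list depending only on $\ell$.
\end{Lemma}

\begin{pf}
Let ${\cal P}$ be the finite set of indecomposable modules in
$I_{e-1}\setminus I_e$. It contains $S=T(p^{e-1}-1)$, which is even of rank
$p^{e-1}$. If $P\in{\cal P}$, then $P\ot T$ lies in $I_{e-1}$ and $D(P\ot T)>0$.
By (\ref{pos}) it has a summand in ${\cal P}$. Choose $P_0=S$ and, successively,
summands $P_i\in{\cal P}$ of $P_{i-1}\ot T$. By (T3), $S$ is a summand of
$Y\ot P_t$ for some tensor power $Y$ of $E$.

The module $L=T(2)$ lies in $I_0\setminus I_1$ if $p\geq5$. If $p=3$ it lies in
$I_1\setminus I_2$, and then $e\geq2$, so that $S\in I_1$. In both cases (T3)
shows that $S$ is a summand of $L\ot E^{\ot j}$ for some $j$.

Let $\alpha$ be the composite of the projections and inclusions
\[
E^{\ot(2+j)}\to L\ot E^{\ot j}\to S\to Y\ot P_t\to Y\ot P_{t-1}\ot T
\to\cdots\to Y\ot P_0\ot T^{\ot t},
\]
and let $\omega$ be the composite of their splittings in the reverse order.
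Put $Z=Y\ot P_0$. Then $\omega\alpha$ is an idempotent whose image is a copy of
$S$, and $\hat\mu\ot1$ acts on that image as $2$. Fixing the choices once for
each pair $(P,T)$ gives a finite list.
\end{pf}

All modules in this lemma are summands of tensor powers of $E$. We carry them on
wires and extend the maps by zero on fixed complements. The steps are then gates
by lemma \ref{fft}.

Suppose a circuit acts on $T^{\ot t}$ as a scalar $\kappa$. We form its
{\em completion} as follows. Create $2+j$ copies of $x$. Apply $\alpha$, the
given circuit and $\omega$ to their first factors. Then contract the last $j$
outputs with the corresponding second factors. The result is a vector
$y\in V^{\ot4}$ with
\begin{equation}\label{value}
\langle\mu,y\rangle=\kappa\,\str\bigl((\hat\mu\ot1)\,\omega\alpha\bigr)
=2p^{e-1}\kappa .
\end{equation}

\vskip.1in
\noindent{\bf The optimal base}
\vskip.1in

\begin{Theorem}\label{main}
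Let $m=2^fm'$ with $m'\geq5$ odd, and let $\ell$ be the largest prime power
dividing $m'$. Assume that $\ell>2^{f+1}$, which is automatic for odd $m$.
Let $\beta_\ell=4+2\cos(\pi/\ell)$ and $0<\varepsilon<1$.
\begin{itemize}
\item[(i)] Hamiltonian cycles can be counted modulo $m$ in time
$(\beta_\ell+\varepsilon)^wn^{O(1)}$.
\item[(ii)] Under randomized SETH they cannot be counted modulo $m$ in time
$(\beta_\ell-\varepsilon)^wn^{O(1)}$.
\end{itemize}
\end{Theorem}

\begin{pf}
(i) Apply theorem \ref{alg} to the prime power factors of $m'$ and, if $f>0$, to
$2^{f+1}$. Combine the answers by the Chinese remainder theorem. All these prime
powers are at most $\ell$, and $\beta_\ell$ increases with $\ell$.

(ii) Note that $\ell=p^e\geq5$, and that counting modulo $m$ counts modulo
$\ell$. Apply lemma \ref{growth}(ii) to $W$ and put
$s=\lfloor\log_2|\Lambda|\rfloor$. Since $2^s\geq c\beta_\ell^b/(2(b+1))$, we can
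fix $b$ so large that
\begin{equation}\label{gap}
(\beta_\ell-\varepsilon)^b\leq2^{(1-\eta)s}\qquad\text{for some }\eta>0 .
\end{equation}
Keep $2^s$ of the indices and identify them with $\{0,1\}^s$.

Let $\varphi$ be a CNF formula on $n$ variables, and split the variables into
$t=\lceil n/s\rceil$ groups of size $s$. Any padding variables are forced to be
false by unit clauses. We use the customary layout \cite{LMS}, with one lane for
each group and one pass across the lanes for each clause. Each lane starts as a
copy of $T$, and $\sum_\lambda\iota_\lambda$ maps it to $b$ wires.

For each clause create one further wire in the state $o$. Apply to this wire and
to each lane in turn the map
\[
\sum_\lambda\phi_\lambda\ot\iota_\lambda\pi_\lambda .
\]
Here $\phi_\lambda$ is the identity of $W$, unless the assignment $\lambda$ to
that group satisfies the clause. In that case it sends $o$ and $d$ to $d$ and
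kills $V$. Then remove the further wire by taking the coefficient of $d$. After
the last clause apply $\sum_\lambda\pi_\lambda$ to each lane.

All these maps are $G$-equivariant, hence gates, and they come from a finite list
that does not depend on $\varphi$. Since
$\pi_\lambda\iota_{\lambda'}=\delta_{\lambda\lambda'}$, the circuit acts on
$T^{\ot t}$ as the number $\#\varphi$ of satisfying assignments.

Form its completion. In doing so, convert each factor $T$ to $b$ wires as soon as
$\alpha$ creates it, and convert it back just before $\omega$ absorbs it. The
width is then $bt+O(1)$. By (\ref{value}) and propositions \ref{plain} and
\ref{graph}, we obtain in polynomial time a graph $\Gamma$ with a path
decomposition of width $bt+O(1)$ and
\[
\hc(\Gamma)\equiv2p^{e-1}\,\#\varphi\pmod{p^e}.
\]
If $\#\varphi\leq1$, this residue is nonzero exactly when $\varphi$ is
satisfiable. By (\ref{gap}), an algorithm as in (ii) would decide this in time
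$2^{(1-\eta)n}|\varphi|^{O(1)}$. As $\eta$ does not depend on the length of the
clauses, this contradicts randomized SETH.
\end{pf}

\vskip.1in
\noindent{\bf The matchings connectivity matrix}
\vskip.1in

Let $r_\ell(k)$ be the number of invariant factors of the integer matrix $M_k$
that are not divisible by $\ell$. Equivalently, it is the least $r$ such that
$M_k$ modulo $\ell$ factors through $(\Z/\ell)^r$.

\begin{Theorem}\label{rank}
For every odd prime power $\ell\geq5$ there are $c,C>0$ such that, for all even
$k\geq2$,
\[
\frac ck\,\bigl(2+2\cos(\pi/\ell)\bigr)^k\ \leq\ r_\ell(k)\ \leq\
C\,\bigl(2+2\cos(\pi/\ell)\bigr)^k .
\]
\end{Theorem}

\begin{pf}
For a plain matching $A$, let $A^x$ be obtained by giving the chord at the first
point the colour $x$. By (\ref{loops}), $\langle A^x,B\rangle=-2M_k(A,B)$.
By lemma \ref{negl}, this pairing is unchanged modulo $\ell$ if $A^x$ is first
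projected to the summand $Q\subset V^{\ot k}$ of lemma \ref{growth}(i). This
proves the upper bound.

For the lower bound apply lemma \ref{growth}(ii) to $V$. Take $t=1$, form the
completion of the circuit $\pi_{\lambda'}\iota_\lambda$, and apply proposition
\ref{plain}. Cut the resulting circuit between the gates that correspond to
$\iota_\lambda$ and $\pi_{\lambda'}$. The cut meets $k'=b+O(1)$ wires, all
labelled $\bullet$. The two halves compose formally to combinations $u_\lambda$
and $v_{\lambda'}$ of matchings of $k'$ points. The first depends only on
$\lambda$ and the second only on $\lambda'$. By (\ref{value}),
\[
u_\lambda^{\rm T}M_{k'}\,v_{\lambda'}=2p^{e-1}\delta_{\lambda\lambda'} .
\]
So $(\Z/p)^{|\Lambda|}$ is a subquotient of $(\Z/\ell)^{r_\ell(k')}$, and
$r_\ell(k')\geq|\Lambda|\geq c\gamma_\ell^b/(b+1)$.

Finally, $M_k$ is a submatrix of $M_{k+2}$. To see this, add the chord
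$\{k+1,k+2\}$ to $A$, and replace the chord $\{i,k\}$ of $B$ by $\{i,k+2\}$ and
$\{k,k+1\}$. Thus $r_\ell(k)$ is nondecreasing and at least $1$, and the bound
follows for all even $k$ after decreasing $c$.
\end{pf}

\noindent{\bf Example (1): small moduli.} Theorem \ref{main} gives the following
bases, rounded to three decimals.
\[
\begin{array}{c|cccccccc}
m&5&7&9&15&25&27&45&105\\ \hline
\ell&5&7&9&5&25&27&9&7\\
\beta_\ell&5.618&5.802&5.879&5.618&5.984&5.986&5.879&5.802
\end{array}
\]

\noindent{\bf Example (2): a square against a squarefree modulus.} The product of
all primes up to $23$ has $\ell=23$. Under randomized SETH, counting modulo this
nine-digit number is therefore exponentially cheaper than counting modulo $25$.

\head{VIII. Discussion}

For every odd modulus $m\geq5$ we have found the optimal base for counting
Hamiltonian cycles by pathwidth. It depends only on the largest prime power
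$\ell$ dividing $m$. The term $2\cos(\pi/\ell)$ is the Frobenius--Perron
dimension of the generating object of the higher Verlinde category of \cite{BEO},
although the proofs use only tilting modules.

We have not determined the optimal base for $m=3$, or for the even moduli outside
the hypothesis of theorem \ref{main}. Lemma \ref{frame} divides by $2$, and for
$\ell=3$ every value $\langle\mu,y\rangle$ in proposition \ref{plain} vanishes
modulo $\ell$. Theorem \ref{alg} still applies in these cases. It shows that
every fixed modulus admits a base strictly below the value $6$ required for exact
counting.

\begin{thebibliography}{99}
\bibitem{BEO} D. Benson, P. Etingof and V. Ostrik, New incompressible symmetric
tensor categories in positive characteristic, Duke Math. J. {\bf 172} (2023).
\bibitem{BCKN} H. L. Bodlaender, M. Cygan, S. Kratsch and J. Nederlof,
Deterministic single exponential time algorithms for connectivity problems
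parameterized by treewidth, Inform. and Comput. {\bf 243} (2015).
\bibitem{CIKP} C. Calabro, R. Impagliazzo, V. Kabanets and R. Paturi, The
complexity of Unique $k$-SAT: an isolation lemma for $k$-CNFs, J. Comput. System
Sci. {\bf 74} (2008).
\bibitem{CLN} R. Curticapean, N. Lindzey and J. Nederlof, A tight lower bound for
counting Hamiltonian cycles via matrix rank, Proc. SODA 2018.
\bibitem{CKN} M. Cygan, S. Kratsch and J. Nederlof, Fast Hamiltonicity checking
via bases of perfect matchings, J. ACM {\bf 65} (2018).
\bibitem{DP} C. De Concini and C. Procesi, A characteristic free approach to
invariant theory, Adv. Math. {\bf 21} (1976).
\bibitem{Don} S. Donkin, On tilting modules for algebraic groups, Math. Z.
{\bf 212} (1993).
\bibitem{GJT} M. R. Garey, D. S. Johnson and R. E. Tarjan, The planar Hamiltonian
circuit problem is NP-complete, SIAM J. Comput. {\bf 5} (1976).
\bibitem{GPT} N. Geer, B. Patureau-Mirand and V. Turaev, Modified quantum
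dimensions and re-normalized link invariants, Compos. Math. {\bf 145} (2009).
\bibitem{GLZ} M. D. Gould, J. R. Links and Y.-Z. Zhang, Type-I quantum
superalgebras, $q$-supertrace and two-variable link polynomials,
arXiv:q-alg/9506024.
\bibitem{HW} T. Heidersdorf and H. Wenzl, Generalized negligible morphisms and
their tensor ideals, Selecta Math. {\bf 28} (2022).
\bibitem{Jan} J. C. Jantzen, {\em Representations of Algebraic Groups}, 2nd ed.,
Amer. Math. Soc., 2003.
\bibitem{LMS} D. Lokshtanov, D. Marx and S. Saurabh, Known algorithms on graphs
of bounded treewidth are probably optimal, ACM Trans. Algorithms {\bf 14} (2018).
\bibitem{TW} D. Tubbenhauer and P. Wedrich, Quivers for $SL_2$ tilting modules,
Represent. Theory {\bf 25} (2021).
\end{thebibliography}

\end{document}
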